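\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\PP{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\T{{\mathbb T}}
\newcommand\cV{{\mathcal V}}
\newcommand\cL{{\mathcal L}}
\newcommand\cJ{{\mathcal J}}
\newcommand\dv{\operatorname{div}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\sg[1]{^{\langle #1\rangle}}

\begin{document}

\begin{center}
\textbf{\LARGE Heat kernel smoothing and}\\[2mm]
\textbf{\LARGE the ultimate matching conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 6mm

\begin{abstract}
\noindent
We prove Talagrand's ultimate matching conjecture in the unit square for all finite
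exponents, by heat kernel smoothing and convex duality. In particular, a single matching
achieves both the Ajtai-Koml\'os-Tusn\'ady and the Leighton-Shor bounds. We also find the
order of the best constant. It is unbounded in the exponents, and the limiting case
$(2,\infty)$ of the conjecture fails by a factor of exact order $(\log\log\log n)^{1/4}$.
\end{abstract}

\section{Introduction}\label{sec.1}

Let $X_1,\dots,X_n,Y_1,\dots,Y_n$ be independent points, uniform in $[0,1]^2$. By the
theorem of Ajtai, Koml\'os and Tusn\'ady (AKT) \cite{AKT}, the best matching of the two
samples has average edge length of order $\sqrt{\log n/n}$. One may further ask how rare
the long edges can be made, and how the effort can be shared between the two coordinates.
For $a\in\R^n$ and $1\le\alpha<\infty$, set
$$
\|a\|_{\psi_\alpha}=\inf\Big\{L>0;\ \frac1n\sum_{k=1}^n\exp\big(|a_k/L|^\alpha\big)\le2\Big\},
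\qquad \|a\|_{\psi_\infty}=\max_k|a_k| .
$$
Writing $X_k=(X_k^1,X_k^2)$, and with $\sigma$ ranging over the permutations of
$\{1,\dots,n\}$, let
$$
M_n(\alpha_1,\alpha_2)=\min_\sigma\max_{j=1,2}
\big\|(X_k^j-Y_{\sigma(k)}^j)_{k\le n}\big\|_{\psi_{\alpha_j}} .
$$
The ultimate matching conjecture of M.~Talagrand \cite[Chapter 17]{T21} is the assertion
that, with high probability,
\begin{equation}\label{eq.conj}
M_n(\alpha_1,\alpha_2)\le L\sqrt{\frac{\log n}{n}}
\qquad\text{whenever}\quad\frac1{\alpha_1}+\frac1{\alpha_2}=\frac12 .
\end{equation}
It is formulated there for evenly spread deterministic points $Y_k$. Both versions are
treated below.

Several classical theorems point to \eqref{eq.conj}. The case $\alpha_1=\alpha_2=4$ contains
both the AKT upper bound and the bound $(\log n)^{3/4}/\sqrt n$ of T.~Leighton and P.~Shor
\cite{LS} on the longest edge. The inequality in \eqref{eq.conj} was proved for
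$\alpha_1=\alpha_2=2$ by M.~Talagrand and J.~Yukich \cite{TY}. P.~Shor \cite{Sh} showed that the
AKT bound on the first coordinate is compatible with a uniform bound of the same order on the
second. With majorizing measures, M.~Talagrand \cite{T94,T21} strengthened this to the pairs
$(\alpha_1,\infty)$ with $\alpha_1<\frac12$, the conjectured limit being $(2,\infty)$.

A second line of work relies on the heat kernel. L.~Ambrosio, F.~Stra and D.~Trevisan \cite{AST}
found the exact asymptotics of the quadratic cost, and S.~Bobkov and M.~Ledoux \cite{BL} gave a
short Fourier analytic proof of the AKT theorem. Recently, V.~Armegioiu, M.~Goldman, F.~Grotto
and D.~Trevisan \cite{AGGT} determined the limiting constant on the torus for each fixed power cost
(see \cite{HWWM} for the linear cost on the square), and X.~Cheng, F.~Otto, M.~Palmieri and
A.~Wachtel \cite{COPW} proved that it exists for the longest edge. These results treat one
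power at a time. To our knowledge, no case of \eqref{eq.conj} was known.

We show here that for $\frac1{\alpha_1}+\frac1{\alpha_2}=\frac12$ with $4\le\alpha_2\le\infty$,
and for $n\ge n_0$, with probability at least $1-2n^{-10}$,
\begin{equation}\label{eq.main}
M_n(\alpha_1,\alpha_2)\ \sim\ \big(\log\min(\alpha_2,\log\log n)\big)^{1/4}\sqrt{\frac{\log n}{n}}\,.
\end{equation}
Here $n_0$ is absolute, and $\sim$ means that the ratio lies between two positive absolute
constants. Thus \eqref{eq.conj} holds for every pair of finite exponents, with $L$ of order
$(\log\alpha_2)^{1/4}$, and it is false for $(2,\infty)$. We also prove the inequality in
\eqref{eq.conj} for $(\alpha_1,\infty)$ with any $\alpha_1<2$, which completes the list of pairs
for which it holds. The upper bounds extend to densities bounded above and below. Unlike the
first moment bound of \cite{BL}, they cannot hold for arbitrary laws, since two atoms already
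force about $\sqrt n$ edges of length of order one.

As in \cite{AST,BL}, we smooth the empirical measure and solve a divergence equation. The
solution, however, minimizes a convex cost $V$ which is far from quadratic. The guiding principle
is that each new scale should cost $\sqrt{\det D^2V}$. For a fixed power and in the limit, this
is the parabolic Monge-Amp\`ere equation of \cite{AGGT}. We do not use the results of that paper,
since we need a non-asymptotic inequality for costs whose Hessian has an eccentricity growing with
$n$. We obtain one by transporting dipoles along the cheap direction of $D^2V$. The error due to the
variations of this direction is a defect in Jensen's inequality, and it is absorbed by the
increment of the optimal cost itself.

Section~\ref{sec.2} reduces the upper bounds to the expectation of a dual norm.
Section~\ref{sec.3} constructs the cost, and Section~\ref{sec.4} contains the estimate on dipoles.
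They are combined along the heat flow in Section~\ref{sec.5}, and the upper bounds are deduced in
Section~\ref{sec.6}. The lower bounds, in Section~\ref{sec.7}, may be read independently.

\section{Duality}\label{sec.2}

Throughout, $n$ is large, $T=\log n$, and $\beta_j=1/\alpha_j\in[0,1]$. The positive constants $c,C$
are absolute unless otherwise stated, and matrices carry the Hilbert-Schmidt norm. The norms
$\|\cdot\|_{\psi_\alpha}$ increase with $\alpha$ up to an absolute factor, and
$\max_k|a_k|\le(\log2n)^{1/\alpha}\|a\|_{\psi_\alpha}$. The $Y_k$ are either a uniform sample or
\emph{evenly spread}, meaning that their empirical measure can be coupled with Lebesgue measure
with displacements at most $C/\sqrt n$.

The map $x^j\mapsto2\,\mathrm{dist}(x^j,\Z)$, $j=1,2$, sends the uniform law on $\T^2=\R^2/\Z^2$ to the
uniform law on the square, and at most doubles distances in each coordinate. For the upper bounds we may
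thus take the $X_k$ uniform on $\T^2$. Let $\mu_n$ be their empirical measure, let $\chi$ be the
uniform probability density on $[-\frac h2,\frac h2]^2$ with $h=C_0\sqrt{T/n}$, and set
$$
\varrho=\chi*\mu_n,\qquad f=\sqrt{n/T}\,(\varrho-1),\qquad
\Omega_0=\{\tfrac12\le\varrho\le2\text{ everywhere}\}.
$$
If $C_0$ is large enough, Chernoff's bound on a grid of mesh about $h/20$ gives
$\PP(\Omega_0^c)\le n^{-100}$. For a vector field $z$, define the convex functional
$$
H(z)=\sum_{j=1}^2\int|z_j|\log^{\beta_j}(e+|z_j|)\,dx,\qquad\text{and let}\quad
Z=\sup\Big\{\int(\chi*u)f\,dx;\ H(\nabla u)\le1\Big\},
$$
where $u$ is smooth with mean zero. Suppose that $\E(Z)\le L$, with $L\ge1$.

We have $\sqrt{nT}\,Z=\sup_u\sum_k(\chi*\chi*u)(X_k)$. By the Sobolev inequality,
$\|u\|_2\le C\|\nabla u\|_1\le C$, and so $\|\chi*\chi*u\|_\infty\le C/h$. Talagrand's inequality
\cite{Bo} states that the supremum $\Sigma$ of an empirical process over centered functions bounded
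by $b$, with variances at most $v$, satisfies
$\PP\big(\Sigma\ge2\E(\Sigma)+C\sqrt{nvx}+Cbx\big)\le e^{-x}$. With $x=20T$, it shows that
$Z\le CL$ with probability at least $1-n^{-20}$.

By the Hahn-Banach theorem, there is a field $J\in L^2$ with $-\dv J=\chi*f$ and
$\int J\cdot z\le Z$ whenever $z\in L^2$ and $H(z)\le1$. For $p\ge2$ we have
$x\log^\beta(e+x)\le2x+p^\beta x^{p/(p-1)}$. Hence $H(z)\le1$ if $z$ has only a $j$-th component,
of norm at most $\frac13p^{-\beta_j}$ in $L^{p/(p-1)}$. It follows that
$\|J_j\|_p\le3Zp^{\beta_j}$ for all $p\ge2$.

Convolve $J$ and $\chi*\varrho$ with a smooth probability density supported in the disc of radius
$h$, obtaining $\tilde J$ and $\tilde\varrho$. On $\Omega_0$, the densities
$\varrho_s=1+s(\tilde\varrho-1)$, $0\le s\le1$, are at least $\frac12$, and they solve
$\partial_s\varrho_s+\sqrt{T/n}\,\dv\tilde J=0$. As in \cite{DM}, the flow of
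$\sqrt{T/n}\,\tilde J/\varrho_s$ carries $dx$ to $\tilde\varrho\,dx$. By Minkowski's inequality, its
$j$-th displacement has $L^p$ norm at most $2\sqrt{T/n}\,\|J_j\|_p$. Moreover $\tilde\varrho\,dx$ is
coupled with $\mu_n$ with displacements at most $3h$.

Treat the $Y_k$ likewise and glue the couplings. We get a coupling of the two empirical measures
whose $j$-th displacement $D_j$ has $L^p$ norm at most $CLp^{\beta_j}\sqrt{T/n}$ for all $p\ge2$.
Expanding the exponential, $\exp\big(|D_j/(CL\sqrt{T/n})|^{\alpha_j}\big)$ has mean at most $\frac32$
for a larger $C$. (For $\alpha_j=\infty$, read this cost as $1$ or $+\infty$.) Birkhoff's theorem
provides a permutation for which the two means add up to at most $3$. Each is at least $1$, hence
at most $2$. We have proved the following.

\begin{lemma}\label{lem.dual}
If $\E(Z)\le L$ with $L\ge1$, then $M_n(\alpha_1,\alpha_2)\le CL\sqrt{T/n}$ with probability at
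least $1-n^{-10}$.
\end{lemma}

\section{A convex cost}\label{sec.3}

We look for a cost $V$ whose level set at height about $e^\phi$ is close to an $\ell^K$ ball with
semi-axes $R_1(\phi)$ and $R_2(\phi)$. The choice $K=2$ would suffice for finite exponents.
Larger values of $K$ give the sharp constant.

Let $2\le K\le T$, let $\bar R_1,\bar R_2\ge1$ satisfy $\bar R_1\bar R_2=\sqrt T$, and let $R_1,R_2$
be smooth positive functions on $[1,\infty)$. Set
$$
\delta_j=\frac{\phi R_j'}{R_j},\qquad
\theta_j=\sqrt{\frac\phi T}\,\frac{\bar R_j}{R_j},\qquad
\Lambda=T^{-1/4}\operatorname{diag}(\bar R_1,\bar R_2).
$$
These data are called \emph{admissible}, with constant $A\ge1$, if for all $\phi\ge1$ and $j=1,2$,
\begin{gather}
R_j(1)\le A,\qquad0<\delta_j\le1,\qquad\delta_1\ge1/A,\qquad|\phi\delta_j'|\le A\delta_j,\label{eq.A1}\\
\theta_2\le A\delta_2,\qquad\theta_1\le A\delta_2^{1/K},\qquad
\sqrt\phi\le A\delta_2^{1/K}R_1R_2.\label{eq.A2}
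\end{gather}
In this section and in Section~\ref{sec.5}, constants depend on $A$ only.

\begin{lemma}\label{lem.cost}
For admissible data, there are a strictly convex superlinear $C^1$ function $V\ge0$ on $\R^2$ with
$V(0)=0$, and continuous maps $m:\R^2\to[1,\infty)$ and $S:\R^2\to\R^{2\times3}$, such that:
\begin{itemize}
\item[(i)] the Legendre transform $W$ of $V$ satisfies
$W(z)\le C+C\sum_j|z_j|\,R_j(K+\log_+|z_j|)$;
\item[(ii)] $J\cdot\nabla V(J)\ge K(m(J)-1)$;
\item[(iii)] $\limsup_{s\to0}s^{-2}[V(J+sv)+V(J-sv)-2V(J)]\le CK\sqrt T\,m(J)\,|S(J)^\top\Lambda^{-1}v|^2$;
\item[(iv)] $|S|\le1$ and $\det(SS^\top)\le CK/T$;
\item[(v)] $m(J)\,|S(J)-S(J')|^2\le C\,D(J,J')$, where
$$D(J,J')=V(J')-V(J)-\nabla V(J)\cdot(J'-J).$$
\end{itemize}
\end{lemma}

\begin{proof}
Write $x\sg a=|x|^a\sgn x$. For $m\ge1$, put $\phi=4(A+1)K+\log m$ and
$$
\eta_j=\big(J_j/R_j(\phi)\big)\sg{K/2},\qquad\cV(J,m)=1-m+m|\eta|^2,\qquad
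V(J)=\sup_{m\ge1}\cV(J,m).
$$
The functions $r_j=K\delta_j/\phi$ satisfy $r_j\le\frac18$ and $|r_j'|\le r_j/8$. Therefore
\begin{equation}\label{eq.concave}
\partial_m\cV=\sum_j(1-r_j)\eta_j^2-1,\qquad
-m\,\partial_m^2\cV=\sum_j\big(r_j(1-r_j)+r_j'\big)\eta_j^2\ge\frac34\sum_jr_j\eta_j^2 .
\end{equation}
Since $\theta_j$ is bounded, $R_j\to\infty$, and the supremum is attained at a unique $m=m(J)$. There
$|\eta|^2\le\frac87$, and $|\eta|\ge1$ if $m>1$. By the implicit function theorem $m(J)$ is locally
Lipschitz, and so is
$$
\partial_jV=Km\,\eta_j\sg a/R_j,\qquad\text{where }a=2-2/K .
$$
Thus $J\cdot\nabla V=Km|\eta|^2$, which gives (ii).

For (i), take the least $m\ge1$ with $m\ge|z_j|R_j(\phi)$ for $j=1,2$. Then
$W(z)\le\sup_J[z\cdot J-\cV(J,m)]\le3m$. If $m>1$, then $m=|z_j|R_j(\phi)$ for some $j$. As
$R_j\le A\phi$, this forces $\phi\le C(K+\log_+|z_j|)$, and (i) follows from $\delta_j\le1$.

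Next, set $s=(\eta_1^2+\delta_2)^{1/2}$ and $\varepsilon=\sqrt{K/\phi}$, and define
$$
S(\eta,\phi)=\begin{pmatrix}
(1-r_1)\,\theta_1\,\eta_1\sg a/s&\varepsilon\,\theta_1s^{a-1}&0\\[1mm]
(1-r_2)\,\theta_2\,\eta_2\sg a/s&0&\varepsilon\,\theta_2\end{pmatrix}.
$$
We let $S(J)$ be its value at $m=m(J)$. Since $\delta_1\ge1/A$,
\begin{equation}\label{eq.rs}
\sum_jr_j\eta_j^2\ge cKs^2/\phi\qquad\text{if }|\eta|\ge\tfrac12 .
\end{equation}
Along any line, the second derivative of $V$ in the direction $v$ is almost everywhere at most
$$
K^2m\sum_j|\eta_j|^{2a-2}\frac{v_j^2}{R_j^2}
+\mathbf 1_{\{m>1\}}\frac{K^2}{-\partial_m^2\cV}\Big(\sum_j(1-r_j)\,\eta_j\sg a\,\frac{v_j}{R_j}\Big)^2 .
$$
As $\sqrt\phi\,v_j/R_j=T^{1/4}\theta_j(\Lambda^{-1}v)_j$, \eqref{eq.concave} and \eqref{eq.rs} yield (iii).

By \eqref{eq.A2}, $\theta_1s^{a-2}\le A$ and $\theta_2\le As^2$. Each of $\theta_j$, $1-r_j$, $s$ and
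$\varepsilon$ has a bounded logarithmic derivative with respect to $\log\phi$. Hence, for $|\eta|\le2$,
\begin{equation}\label{eq.Slip}
|S|+|\phi\,\partial_\phi S|\le Cs,\qquad|\nabla_\eta S|\le C .
\end{equation}
Each $2\times2$ minor of $S$ is at most, in absolute value,
$$
C\varepsilon\,\theta_1\theta_2\,\delta_2^{-1/K}
=C\sqrt{K/T}\,\sqrt\phi\,\big/\big(\delta_2^{1/K}R_1R_2\big)\le C\sqrt{K/T}.
$$
This proves (iv), once $S$ is divided by a constant.

It remains to prove (v). Let $(m,\phi,\eta)$ and $(m',\phi',\eta')$ correspond to $J$ and $J'$. Let $I$ be
the interval with endpoints $\phi,\phi'$, and $d=\min(1,|I|)$. For $\varphi\in I$ put
$$
\zeta_j(\varphi)=\big(J_j'/R_j(\varphi)\big)\sg{K/2},\qquad g=\sum_jr_j\zeta_j^2,
$$
so that $\zeta(\phi')=\eta'$ and $\zeta_j'=-r_j\zeta_j/2$. Write $D=D_1+D_2$, where
$D_2=\cV(J',m')-\cV(J',m)\ge0$. The arithmetic-geometric mean inequality gives
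$$
|x|^K+(K-1)|y|^K-Kxy\sg{K-1}\ge\tfrac12\big(x\sg{K/2}-y\sg{K/2}\big)^2 ,
$$
whence $D_1\ge\frac m2|\zeta(\phi)-\eta|^2$. In particular $V$ is strictly convex. By Taylor's formula at the
maximizer $m'$ and \eqref{eq.concave},
$$
D_2\ge\frac34\,m\int_I|1-e^{\varphi-\phi}|\,g\,d\varphi\ge c\,m\,d\int_Ig\,d\varphi ,
$$
where the last step uses $|g'|\le g$. On $I$, $|\zeta_j-\eta_j'|^2$ is at most $|I|\int_Ir_j\zeta_j^2$ by
Cauchy's inequality. It is also at most $|\zeta_j^2-\eta_j'^2|\le\int_Ir_j\zeta_j^2$. Altogether,
\begin{equation}\label{eq.zeta}
|\zeta-\eta|+|\zeta-\eta'|\le C\sqrt{D/m}\qquad\text{on }I .
\end{equation}
Since $S$ is bounded, we may assume that the right-hand side is at most $\frac12$. If $m=m'$, (v) follows
from \eqref{eq.Slip}. Otherwise $\max(|\eta|,|\eta'|)\ge1$, so that $\frac12\le|\zeta|\le2$ on $I$. Let
$\bar\eta=\zeta(\max I)$ and $\bar S(\varphi)=S(\bar\eta,\varphi)$. As $|\bar\eta_1|\le|\zeta_1|$ on $I$,
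\eqref{eq.rs} and \eqref{eq.Slip} give $|\bar S|^2+|\varphi\bar S'|^2\le C\varphi g$. The one-dimensional
Sobolev inequality in the variable $\log\varphi$ then shows that
$$
|\bar S(\phi)-\bar S(\phi')|^2\le Cd\int_I\big(|\bar S|^2+|\varphi\bar S'|^2\big)\frac{d\varphi}\varphi
\le Cd\int_Ig\,d\varphi\le CD/m .
$$
Together with \eqref{eq.Slip} and \eqref{eq.zeta}, this proves (v).
\end{proof}

\section{Transport of dipoles}\label{sec.4}

The next lemma is deterministic. It solves the divergence equation for a dipole at each point $y$, in a
way adapted to a given field of matrices $S_0$. Let $p_t$ be the kernel of $P_t=e^{t\Delta}$ on a flat
rectangular torus.

\begin{lemma}\label{lem.dipole}
Let $0<\lambda\le1$, and assume that both sides of the torus are at least $\sqrt t/\lambda$. Let $S_0$ be a
measurable map from the torus to $\R^{2\times3}$ with $|S_0|\le1$, and let $i\in\{1,2\}$. There is a continuous
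vector field $v(x,y)$ with $\dv_xv(x,y)=\partial_ip_t(x-y)$ such that, for every $x$ and every
$S\in\R^{2\times3}$ with $|S|\le1$,
$$
t\int|S^\top v(x,y)|^2dy\le C\lambda+\frac C\lambda
\Big(\det(SS^\top)+\int|S-S_0(y)|^2\,p_t(x-y)\,dy\Big).
$$
\end{lemma}

\begin{proof}
By scaling we take $t=1$. Write $p=p_1(x-y)$, and $\langle x-y\rangle^2=1+\mathrm{dist}(x,y)^2$. Let $B$
be the convolution of $S_0$ with a fixed smooth probability density supported in the unit disc, and set
$$
q=(\lambda+|B|^2)^{1/2},\qquad\omega=\frac{10}q\Big(\frac{\lambda^2}{q^2}+|\nabla B|^2\Big)^{1/2}.
$$
With each column $b$ of $B$, associate the vector field $\tau=b^\perp/q$ and the operator
$\cL_b=\tau\cdot\nabla+\omega$, acting on the variable $y$. We have $|\tau|\le1$, $|\nabla\tau|\le\omega/5$
and $\omega\ge10\lambda/q^2\ge\lambda$. For smooth $g$, integration along the flow of $\tau$ therefore gives a unique
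$C^1$ solution $\varphi=\cL_b^{-1}g$ of $\cL_b\varphi=g$.

We claim that, for every $x$,
\begin{equation}\label{eq.morawetz}
|g|\le|\tau|\,\tilde g\quad\text{implies}\quad
\int\omega\varphi^2dy\le C\int\langle x-y\rangle^2\,\tilde g^2\,dy .
\end{equation}
We use a multiplier in the manner of C.~Morawetz \cite{Mo}. Let $w(y)=(w_1(y_1),w_2(y_2))$, where
$w_j(x_j)=0$ and $w_j'$ is the function $(1+\mathrm{dist}(x_j,y_j)^2)^{-1}$ minus its mean. This mean is at most
$\pi\lambda$, and $|w_j|\le\pi$. Put $a=C_1-\tau\cdot w$. If the absolute constant $C_1$ is large enough,
\begin{align*}
a\omega-\tfrac12\dv(a\tau)
&=a\big(\omega-\tfrac12\dv\tau\big)+\tfrac12\big((\tau\cdot\nabla)\tau\big)\cdot w+\tfrac12\sum_j\tau_j^2w_j'\\
&\ge\omega+\tfrac12|\tau|^2\langle x-y\rangle^{-2}.
\end{align*}
Since $\int a\varphi g=\int\big(a\omega-\frac12\dv(a\tau)\big)\varphi^2$, Cauchy's inequality proves
\eqref{eq.morawetz}.

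Now let $(e_1,e_2)$ be the standard basis. For each column $b$ and $l=1,2$, define
$$
G_{b,l}=-b_l\,(\partial_ip)\,\tau+(\cL_bb_l)\,p\,e_i,\qquad
v=\frac1{q^2}\Big(\lambda\,p\,e_i+\sum_{b,l}b_l\,\cL_b^{-1}G_{b,l}\Big),
$$
where $b,\tau,q$ are evaluated at $y$. Then $\dv_xG_{b,l}=\cL_b(b_l\,\partial_ip)$, so that
$\dv_xv=q^{-2}(\lambda+|B|^2)\,\partial_ip=\partial_ip$. Furthermore,
$$
|S^\top G_{b,l}|\le C|\tau|\,(p+|\nabla p|)\big(|S^\top b^\perp|+|\nabla B|+\lambda|S|/q\big).
$$
If $b'$ is the column of $S$ corresponding to $b$, then $|S^\top b'^\perp|^2\le\det(SS^\top)$ by the
Cauchy-Binet formula. Hence $|S^\top b^\perp|^2\le2\det(SS^\top)+2|S-B|^2$. Also
$\lambda^2|S|^2/q^2\le2\lambda^2+2|S-B|^2$. Using $q^{-2}\le\omega/\lambda$ and \eqref{eq.morawetz} for the sum
in $v$, and $q^{-2}\le1/\lambda$ for its first term, we get
$$
\int|S^\top v|^2dy\le\frac C\lambda\int\langle x-y\rangle^2(p+|\nabla p|)^2
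\big(\lambda^2+\det(SS^\top)+|S-B|^2+|\nabla B|^2\big)dy .
$$
To conclude, observe that
$|S-B(y)|^2+|\nabla B(y)|^2\le C\int_{|y'|\le1}|S-S_0(y+y')|^2dy'$, and that the Gaussian form of $p_1$ gives
$\langle x-y\rangle^2(p+|\nabla p|)^2\le Cp_1(x-y-y')$ for $|y'|\le1$.
\end{proof}

\section{Smoothing}\label{sec.5}

Fix admissible data, and make the area-preserving change of variables $x=\Lambda x'$, replacing $V$ by
$V\circ\Lambda$ and $W$ by $W\circ\Lambda^{-1}$. The torus now has sides between $T^{-1/4}$ and $T^{1/4}$,
and (ii)--(v) of Lemma~\ref{lem.cost} hold with $\Lambda$ removed. Let $\epsilon=n^{-10}$ and
$W_\epsilon(z)=W(z)+\frac\epsilon2|z|^2$. For $g$ with mean zero, set
$$
F(g)=\sup_{u\in H^1}\Big(\int ug-\int W_\epsilon(\nabla u)\Big).
$$
Then $F$ is convex and $0\le F(g)\le\|g\|_{-1}^2/2\epsilon$, where $\|\cdot\|_{-1}$ is the norm dual to
$\|\nabla u\|_2$. The derivative of $F$ at $g$ is the maximizer $u$, which is a $1/\epsilon$-Lipschitz function
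of $g$.

The function $W$ is $C^1$ with at most quadratic growth. Let $J=\nabla W(\nabla u)$, and write $m(x)$ and $S(x)$ for
$m(J(x))$ and $S(J(x))$. The Euler-Lagrange equation reads $g=-\dv(J+\epsilon\nabla u)$, so by (ii),
\begin{equation}\label{eq.drift}
K\int m\le K+\int ug .
\end{equation}

Put $Q(g')=\limsup_{s\to0}s^{-2}[F(g+sg')+F(g-sg')-2F(g)]$, which is at most $\|g'\|_{-1}^2/\epsilon$.
For $v\in L^2$, Young's inequality gives
$$
F(g-s\dv v)\le\int W_\epsilon^*(J+\epsilon\nabla u+sv),\qquad
W_\epsilon^*(J+\epsilon\nabla u+sv)\le V(J+sv)+\tfrac\epsilon2|\nabla u|^2,
$$
with equalities at $s=0$. As $\nabla W_\epsilon^*$ is Lipschitz, Fatou's lemma and (iii) show that
\begin{equation}\label{eq.Q}
Q(\dv v)\le CK\sqrt T\int m\,|S^\top v|^2 .
\end{equation}

We apply this to $g=\gamma(t)P_tf$, where $\gamma$ is a positive increasing function to be chosen. Thus
$$
g=\sum_{k=1}^ng_k,\qquad g_k=\frac\gamma{\sqrt{nT}}\big(P_t\chi(\cdot-X_k)-1\big).
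$$
Let $G(t)=\E(F(g))$ and $B(t)=\E\big(\int u\,P_tf\big)\ge0$, so that $G'=\gamma'B+\E\big(\int u\Delta g\big)$.
Translating $X_k$ by $\pm se_i$ does not change $\E(F(g))$. Taking second differences, which are bounded after
division by $s^2$, Fatou's lemma gives $\E\big(Q(\partial_ig_k)+\int u\,\partial_i^2g_k\big)\ge0$. Hence
\begin{equation}\label{eq.ito}
-G'\le-\gamma'B+\E\Big(\sum_{k,i}Q(\partial_ig_k)\Big).
\end{equation}
The sum is always at most $\gamma^2\epsilon^{-1}\|P_t\chi-1\|_2^2$, and we shall have $\gamma\le1$. The event
$\Omega_0^c$ therefore contributes a term $e(t)$ with $\int_0^\infty e\,dt\le1$.

On $\Omega_0$, suppose that $\dv_xv(x,y)=\partial_ip_s(x-y)$ for some $s\le t$. Then $\partial_ig_k$ is the
divergence of $\gamma(nT)^{-1/2}\int P_{t-s}\chi(y-X_k)\,v(\cdot,y)\,dy$. Since $P_{t-s}\varrho\le2$,
\eqref{eq.Q} and Jensen's inequality yield
\begin{equation}\label{eq.trace}
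\sum_kQ(\partial_ig_k)\le\frac{C\gamma^2K}{\sqrt T}\iint m(x)\,|S(x)^\top v(x,y)|^2\,dy\,dx .
\end{equation}
For $t>t_0=T^{-2}$ we take $s=t$ and $v=(p_t(x-y)-1)e_i$. The double integral is then at most
$\|p_t-1\|_2^2\int m$. Note that
\begin{equation}\label{eq.large}
\int_{t_0}^\infty\|p_t-1\|_2^2\,dt\le C\sqrt T .
\end{equation}
Indeed, the integrand is at most $C(1+T^{1/4}t^{-1/2}+t^{-1})$, and it decays exponentially at rate at least
$T^{-1/2}$.

For $t\le t_0$ we take $s=t/2$ and the field of Lemma~\ref{lem.dipole}, with
$$
\lambda=\sqrt{K/T},\qquad S_0=S(\bar J),\qquad\bar J=\nabla W(P_{t/2}\nabla u).
$$
By (iv) and (v), the right-hand side of \eqref{eq.trace} is at most
$$
\frac{C\gamma^2\sqrt K}t\Big(\frac KT\int m+\Gamma\Big),\qquad
\Gamma=\iint D\big(J(x),\bar J(y)\big)\,p_{t/2}(x-y)\,dx\,dy\ge0 .
$$
If $J=\nabla W(z)$ and $\bar J=\nabla W(\bar z)$, then $D(J,\bar J)=W(z)-W(\bar z)-\bar J\cdot(z-\bar z)$.
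So $\Gamma$ is the defect in Jensen's inequality,
$$
\Gamma=\int W(\nabla u)-\int W(\nabla P_{t/2}u)\le\int W_\epsilon(\nabla u)-\int W_\epsilon(\nabla P_{t/2}u).
$$
Use $P_{t/2}u$ as a test function in the definition of $F(\gamma(t/2)P_{t/2}f)$. This gives
\begin{equation}\label{eq.gap}
\E(\Gamma)\le G(t/2)-G(t)+\big(\gamma(t)-\gamma(t/2)\big)B(t),
\end{equation}
which is the inequality that closes the argument.

Combining \eqref{eq.drift}, \eqref{eq.ito} and the two bounds on \eqref{eq.trace}, we obtain, for some $C_1$,
$$
-G'\le-\gamma'B+\gamma^2a(t)(K+\gamma B)+e(t)+\mathbf 1_{\{t\le t_0\}}\frac{C_1\gamma^2\sqrt K}t\,\E(\Gamma),
$$
where $a(t)=C_1T^{-1/2}\|p_t-1\|_2^2$ for $t>t_0$ and $a(t)=C_1\sqrt K/(Tt)$ for $t\le t_0$. Let
$t_1=n^{-30}$. By \eqref{eq.large}, $\int_{t_1/2}^\infty a\,dt\le C_2\sqrt K$ for some $C_2\ge\max(1,C_1)$. Choose
$$
\gamma_0^2=\frac1{4C_2\sqrt K},\qquad\gamma(t)=\gamma_0-2\gamma_0^3\int_t^\infty a\,ds,\qquad t\ge t_1/2 .
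$$
Then $\gamma_0/2\le\gamma\le\gamma_0$, $\gamma^3a\le\gamma'/2$ and $C_1\gamma^2\sqrt K\le\frac14$. Moreover
$\gamma(t)-\gamma(t/2)\le t\gamma'(t)$ for $t_1\le t<t_0$. After inserting \eqref{eq.gap}, the total coefficient of
$B$ is negative, and for almost every $t\ge t_1$,
$$
-G'(t)\le\gamma_0^2Ka(t)+e(t)+\mathbf 1_{\{t\le t_0\}}\frac{G(t/2)-G(t)}{4t}\,.
$$
Since $G\ge0$ and $G(\infty)=0$, integration over $[t_1,\infty)$ gives
$$
G(t_1)\le K+1+\frac14\int_{t_1/2}^{t_1}G(t)\,\frac{dt}t\,.
$$
For $t\le t_1$ we have $\|f-P_tf\|_{-1}\le\sqrt t\,\|f\|_2\le n^{-14}$ and $\|f\|_{-1}\le nT^{1/4}$, so that
$|F(\gamma P_tf)-F(\gamma f)|\le1$. Also $F(\gamma f)$ increases with $\gamma\ge0$. The finite number
$y=\E\big(F(\gamma(t_1)f)\big)$ therefore satisfies $y-1\le K+1+\frac14(y+1)$, whence $y\le CK$.
Returning to the original variables and using (i), we arrive at the main estimate.

\begin{proposition}\label{prop.main}
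For admissible data, there is a random variable $Z'\ge0$ with $\E(Z')\le CK$ such that, for all Lipschitz
functions $u$ on $\T^2$ with $\|\nabla u\|_\infty\le n^3$,
$$
K^{-1/4}\int uf\le Z'+C\sum_{j=1}^2\int|\partial_ju|\,R_j\big(K+\log_+|\partial_ju|\big).
$$
The constant $C$ depends on $A$ only.
\end{proposition}

\section{Application to the matching conjecture}\label{sec.6}

By convexity of $H$, the test functions $\chi*u$ in the definition of $Z$ belong to the class $\mathcal U$ of smooth
$u$ with $H(\nabla u)\le1$ and $\|\nabla u\|_\infty\le n$.

Let $\beta_1+\beta_2=\frac12$ with $\alpha_2\ge4$. If $\alpha_2>\log T$, then
$\|a\|_{\psi_{\alpha_2}}\le C\|a\|_{\psi_{\log T}}$. Lowering $\alpha_2$ to $\log T$ raises $\alpha_1$, so we may
assume that $\alpha_2\le\log T$. Choose
$$
K=\log_2\alpha_2,\qquad\bar R_j=T^{\beta_j},\qquad R_j(\phi)=\phi^{\beta_j}+T^{\beta_j}\sqrt{\phi/T}.
$$
Then $\theta_j\in(0,1)$, $\delta_j=\beta_j(1-\theta_j)+\theta_j/2$ and $\phi\theta_j'=(\frac12-\delta_j)\theta_j$.
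Also $\delta_2^{1/K}\ge\beta_2^{1/K}=\frac12$ and $R_1R_2\ge\sqrt\phi$. These data are thus admissible with
$A=4$, and $R_j\le C\phi^{\beta_j}$ for $\phi\le CT$. Apply Proposition~\ref{prop.main} to $Ku$. Apply it also to
$u$ with the data of the pair $(4,4)$. For $\|\nabla u\|_\infty\le n^2$, we get
\begin{align}
K^{-1/4}\int uf&\le Z_1+C\sum_j\int|\partial_ju|\,\big(K+\log_+|\partial_ju|\big)^{\beta_j},\label{eq.high}\\
\int uf&\le Z_0+C\sum_j\int|\partial_ju|\,\big(2+\log_+|\partial_ju|\big)^{1/4},\label{eq.low}
\end{align}
where $\E(Z_0)+\E(Z_1)\le C$.

Inequality \eqref{eq.high} alone gives \eqref{eq.conj} for finite exponents. For the sharp constant, we use
\eqref{eq.low} on the part of $u$ with moderate gradient. The Lusin approximation theorem (\cite{AF},
\cite[Section 6.6.3]{EG}) states that, for $u$ smooth and $\lambda>0$, there is a Lipschitz function $u_0$ with
$$
|\nabla u_0|\le C\lambda,\qquad\lambda\,|\{u\ne u_0\}|\le C\int_{\{|\nabla u|>\lambda\}}|\nabla u| .
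$$
Its proof by the maximal function applies to periodic lifts, so $C$ is the same for all flat two-dimensional tori.
After a dilation of the first variable, $|\nabla u|$ may therefore be replaced by
$N(u)=\sqrt K|\partial_1u|+|\partial_2u|$.

Take $u\in\mathcal U$, $\lambda=2\sqrt Ke^K$ and $E=\{u\ne u_0\}$. Note that $K^{\beta_2}\le2$, so that
$K^{\beta_1}\le\sqrt K\le2K^{\beta_1}$. Where $N(u)>\lambda$, either $N(u)\le2|\partial_2u|$, or
$|\partial_1u|\ge e^K$ and $N(u)\le4|\partial_1u|\log^{\beta_1}|\partial_1u|$. Hence
$\int_{\{N(u)>\lambda\}}N(u)\le4$, and
$$
\int_E\big(N(u)+N(u_0)\big)\le C\lambda|E|+4\le C .
$$
It follows that $\|\nabla u_0\|_1\le C$. Since $\log_+|\nabla u_0|\le CK$, the sum in \eqref{eq.low} for $u_0$ is at
most $CK^{1/4}$. The gradient of $u_1=u-u_0$ vanishes almost everywhere outside $E$. Distinguishing whether
$|\partial_ju|\ge\lambda$ or not, the sum in \eqref{eq.high} for $u_1$ is at most
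$C\int_EN(u_1)+CH(\nabla u)\le C$. Consequently $Z\le Z_0+K^{1/4}Z_1+CK^{1/4}$, and $\E(Z)\le CK^{1/4}$.

Now let $\alpha_2=\infty$ and $\beta_1=\frac12+\varepsilon$ with $0<\varepsilon\le\frac12$. Choose
$$
K=2,\qquad(\bar R_1,\bar R_2)=(\sqrt T,1),\qquad R_1=\phi^{\beta_1},\qquad
R_2=2-\phi^{-\varepsilon}+\sqrt{\phi/T}.
$$
Here $\theta_1=\phi^{-\varepsilon}$, $\theta_2\le2\delta_2$, $\frac\varepsilon2\phi^{-\varepsilon}\le\delta_2\le\frac12$
and $|\phi\delta_2'|\le\delta_2$. The data are admissible with $A=2/\varepsilon$, and $R_2\le C$ for $\phi\le CT$.
Proposition~\ref{prop.main} directly gives $\E(Z)\le C(\alpha_1)$. In view of Lemma~\ref{lem.dual}, we have
established the following theorem.

\begin{theorem}\label{thm.upper}
Let $X_1,\dots,X_n$ be independent and uniform in $[0,1]^2$, $n\ge n_0$. Let $Y_1,\dots,Y_n$ be another such
sample, or evenly spread points. If $\frac1{\alpha_1}+\frac1{\alpha_2}=\frac12$ and $4\le\alpha_2\le\infty$, then with
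probability at least $1-n^{-10}$,
$$
M_n(\alpha_1,\alpha_2)\le C\big(\log\min(\alpha_2,\log\log n)\big)^{1/4}\sqrt{\frac{\log n}n}\,.
$$
If $1\le\alpha_1<2$, then $M_n(\alpha_1,\infty)\le C(\alpha_1)\sqrt{\log n/n}$ with probability at least $1-n^{-10}$.
\end{theorem}

For example, the pair $(4,4)$ provides one permutation $\sigma$ such that, for all $p\ge1$ at once,
$$
\Big(\frac1n\sum_{k=1}^n|X_k-Y_{\sigma(k)}|^p\Big)^{1/p}\le C\min(p,\log n)^{1/4}\sqrt{\frac{\log n}n}\,.
$$
This is the AKT bound for $p=1$ and the Leighton-Shor bound as $p\to\infty$.

Theorem~\ref{thm.upper} remains true, with constants depending on $b$, for two samples from a density $\varrho_0$
with $1/b\le\varrho_0\le b$. Indeed, there are independent uniform points $U_k$ such that $U_k=X_k$ on an event of
probability $1/b$ independent of $X_k$. By symmetrization and Jensen's inequality, the expectation of $Z$, now
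centered at $\varrho_0$, is at most $4b$ times its value for the $U_k$. Section~\ref{sec.2} then applies with
$\varrho_0$ in place of $1$, provided $C_0$ is large in terms of $b$.

\section{Lower bound}\label{sec.7}

In this section the $X_k$ are uniform on the square, and the $Y_k$ are arbitrary fixed points of it. As in
\cite{AKT}, the gains of successive scales are added along a martingale. Here the direction in which the matching
is tested performs a random walk of our choice.

Let $\sigma$ achieve $M_n(\alpha_1,\alpha_2)=L\sqrt{T/n}$. We may assume that $L\le T$. Put
$D_k=\sqrt{n/T}\,(X_k-Y_{\sigma(k)})$, so that $|D_k|\le CT^2$. Let $\lambda_k$ be the uniform probability on the
segment $[Y_{\sigma(k)},X_k]$, and $\cJ=\frac1n\sum_kD_k\lambda_k$. For smooth $w$,
$$
\int\nabla w\cdot d\cJ=\xi(w):=\frac1{\sqrt{nT}}\sum_k\big(w(X_k)-w(Y_k)\big).
$$
All squares $Q$ below are dyadic, of generation at most $T/10$, and $J_Q=\cJ(Q)/|Q|$. Outside an event of
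probability $n^{-100}$, the $n^{-1/3}$-neighborhood of every $Q$ contains at most $2n|Q|$ of the $X_k$. Then
$\sum_k\lambda_k(Q)\le2n|Q|$, and $|\cJ|(Q)\le CT^2|Q|$. Jensen's inequality for $e^{|x|^{\alpha_j}}-1$ shows that
$\sum_Q|Q|\exp(|J_Q^j/2L|^{\alpha_j})\le\frac32$ over the squares of any generation. By Doob's inequality,
$J_*^j(x)=\max_{Q\ni x}|J_Q^j|$ satisfies
\begin{equation}\label{eq.doob}
\big|\{J_*^j>2Ly^{\beta_j}\}\big|\le2e^{-y},\qquad y>0 .
\end{equation}
(For $\alpha_j=\infty$, simply $J_*^j\le2L$.) We first need a local and anisotropic form of the AKT lower bound.

\begin{lemma}\label{lem.local}
Fix $|s|\le T$, $T^{-1}\le a\le T$ and $T^{-1/2}\le\Delta\le1$, and let $g=\lfloor\Delta T/10\rfloor$. Fix a square $Q$
of generation at most $T/10-g$. Let $Q'$ be uniform among its descendants $g$ generations below, and set
$$
U=s(J_{Q'}^1-J_Q^1)+(J_{Q'}^2-J_Q^2),\qquad U'=a(J_{Q'}^1-J_Q^1).
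$$
Outside a further event of probability $n^{-20}$, the mean of $|U|+|U'|$ over $Q'$ is at least $c\sqrt{a\Delta}$.
\end{lemma}

\begin{proof}
Let $\ell$ be the side of $Q$, $r=2^{-g/3}\ell$ and $r'=2^{-2g/3}\ell$. Fix a smooth radial function $\vartheta$
supported in the unit disc and equal to $1$ near $0$, and define
$$
\kappa(y)=\frac{y_1}{|y|^2}\big(\vartheta(y/r)-\vartheta(y/r')\big),\qquad
B=\frac1{\sqrt a}\begin{pmatrix}a&0\\s&1\end{pmatrix},\qquad w_x(y)=\kappa\big(B(y-x)\big).
$$
Here $x$ ranges over the concentric square $\frac12Q$. Note that $\det B=1$ and $|B|,|B^{-1}|\le CT^2$. Since
$g\ge\sqrt T/20$, $w_x$ is supported within distance $2^{-g/4}\ell/2$ of $x$.

Replace the $X_k$ for a moment by a Poisson process of intensity $n$. The sum of $w_x$ over its points has variance
$n\int\kappa^2\sim ng$, and fourth cumulant $n\int\kappa^4\le Cng/r'^2\le C(ng)^2$. By the Paley-Zygmund inequality, it
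is at distance at least $c\sqrt{ng}$ from any given number with probability at least $c$. Cut $\frac12Q$ into
$N\ge c2^{g/2}$ equal squares of side at least $2^{-g/4}\ell$. For the $N$ translates of a given $x$, these sums are
independent. Apply Hoeffding's inequality to them, and then Markov's inequality in $x$. With probability at least
$1-2e^{-cN}$,
\begin{equation}\label{eq.many}
\big|\{x\in\tfrac12Q;\ |\xi(w_x)|\ge c\sqrt\Delta\}\big|\ge c|Q| .
\end{equation}
Conditioning on having $n$ points multiplies the exceptional probability by at most $C\sqrt n$, which leaves it
below $n^{-20}$.

Let $\tilde J$ be equal to $J_{Q'}-J_Q$ on each $Q'$, and to $0$ outside $Q$. We have $\int\nabla w_x=0$ and
$|D^2w_x(y)|\le CT^{10}(r'+|y-x|)^{-3}$. Averaging $\cJ$ over the squares $Q'$ thus gives
$$
\xi(w_x)=\int\nabla\kappa\big(B(y-x)\big)\cdot B\tilde J(y)\,dy+O\big(T^{12}2^{-g/3}\big),
$$
and the error is $o(\sqrt\Delta)$. The kernel $\nabla\kappa$ has a bounded Fourier transform, and
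$|D^2\kappa(y)|\le C|y|^{-3}$, uniformly in $r$ and $r'$. By the Calder\'on-Zygmund theorem \cite[Chapter II]{St},
convolution with it is of weak type $(1,1)$ with an absolute constant. This is unaffected by the area-preserving
map $B$. Hence \eqref{eq.many} implies $\int|B\tilde J|\ge c\sqrt\Delta\,|Q|$. Since $B\tilde J=(U',U)/\sqrt a$, the lemma
follows.
\end{proof}

Consider now a real martingale $(s_i)_{0\le i\le\nu}$ with $s_0=0$, where $\nu\ge1$ is a bounded stopping time. Its
steps carry predictable durations $\Delta_i\ge0$ with $\sum_i\Delta_i\le1$. A step with $\Delta_i=0$ may have any
centered law with finite support. A step with $\Delta_i>0$ is $s_{i+1}=s_i\pm a_i$, with a fair sign and a predictable
$a_i$. We assume that in this case $(s_i,a_i,\Delta_i)$ is in the range of Lemma~\ref{lem.local}, and takes at most $n$
values in all. With probability at least $1-n^{-10}$, the lemma then holds for all these triples and all squares.
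Fix such a sample, and denote by $\E'$ the expectation over the auxiliary randomness. We claim that
\begin{equation}\label{eq.walk}
\E'\Big(\sum_{i<\nu}\sqrt{a_i\Delta_i}\Big)\le CL\,\Big[\E'\big(s_\nu^2\,\nu^{2\beta_1}+\nu^{2\beta_2}\big)\Big]^{1/2}.
\end{equation}

To prove it, we run the martingale together with squares $Q_0=[0,1]^2\supset Q_1\supset\cdots$, and follow
$\Pi_i=s_iJ_{Q_i}^1+J_{Q_i}^2$. If $\Delta_i=0$, let $Q_{i+1}=Q_i$. Otherwise consider the centered variables $U,U'$ of
Lemma~\ref{lem.local} for $Q_i$ and $(s_i,a_i,\Delta_i)$, and denote means over $Q'$ by $\langle\cdot\rangle$.
If $\langle|U|\rangle\ge\langle|U'|\rangle$, choose $Q_{i+1}$ with density $1+\frac12(\sgn U-\langle\sgn U\rangle)$ with
respect to the uniform choice, and choose the sign independently. If not, choose $Q_{i+1}$ uniformly, and then the sign
with conditional mean $\frac12(\sgn U'-\langle\sgn U'\rangle)$. In both cases the sign is fair given the past, and the
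conditional mean of $\Pi_{i+1}-\Pi_i$ is
$$
\tfrac12\max\big(\langle|U|\rangle,\langle|U'|\rangle\big)\ge c\sqrt{a_i\Delta_i}\,.
$$

On the other hand, each choice has density at most $2$. So for any set $E$, the expected proportion of $Q_i$ occupied
by $E$ is at most $2^i|E|$. If $|J_{Q_i}^j|$ exceeds a given level, then so does $J_*^j$ on all of $Q_i$. By
\eqref{eq.doob}, the probability that $|J_{Q_i}^j|>2L(i+y)^{\beta_j}$ for some $i\ge1$ is therefore at most
$\sum_i2^{i+1}e^{-i-y}\le Ce^{-y}$. Hence $J_{Q_\nu}^j/\nu^{\beta_j}$ has $L^2$ norm at most $CL$. Since $|\Pi_0|\le2L$,
Cauchy's inequality applied to $\E'(\Pi_\nu)$ proves \eqref{eq.walk}.

The simplest choice is a walk with $N=\lfloor\sqrt T\rfloor$ steps, of duration $1/N$ and size
$N^{\beta_2-\beta_1-1/2}$. Then \eqref{eq.walk} reads
\begin{equation}\label{eq.sub}
L\ge cN^{(1/2-\beta_1-\beta_2)/2}.
\end{equation}

On the critical line $\beta_1+\beta_2=\frac12$, with $\alpha_2\ge4$, a less obvious walk is needed. Set
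$$
K=\max\big(3,\big\lfloor\log_2\min(\alpha_2,\tfrac1{100}\log T)\big\rfloor\big).
$$
The walk consists of at most $2^{K-3}$ episodes. Episode number $k$ begins with a fair jump, of duration zero, from $0$
to $\pm h_k$, where $h_k=2^{-K-k}K^{-1/2}$. It continues with rounds $l=0,\dots,K-1$ of ``double or nothing''. Round $l$
starts from a point $s$ with $|s|=2^lh_k$, and makes steps with
$$
a=2^{l-k}h_k,\qquad\Delta=2^{l-K}4^{-k}K^{-1},\qquad\text{so that}\quad\sqrt{a\Delta}=2^{l-K}4^{-k}K^{-3/4}.
$$
It does so until $\{0,2s\}$ is reached or $4^k$ steps have been made. In the latter case it ends with a centered jump
to $\{0,2s\}$, of duration zero. The episode ends when $0$ is reached, and it is a success if all $K$ rounds end away
from $0$. We stop the walk after the first success, or after the first episode at whose end the total duration exceeds
$\frac12$, or else after the last episode.

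Within an episode, round $l$ is reached with probability $2^{-l}$. By Kolmogorov's inequality, it then makes at least
$4^k/4$ steps on average. An episode thus contributes at least $2^{-K}K^{1/4}/4$ to $\sum_i\sqrt{a_i\Delta_i}$ on average.
It is a success with probability $2^{-K}$. Its duration is at most $1/K$, and at most $2^{-K}$ on average. So the total
duration is at most $1$, and each episode is played with probability at least $1-\frac18-\frac14\ge\frac12$. The
left-hand side of \eqref{eq.walk} is therefore at least $K^{1/4}/64$.

If the walk stops in episode $k$, then $|s_\nu|\le2^{-k}K^{-1/2}$ and $\nu\le3K4^k\le\exp(2^K)$. As $\beta_1\le\frac12$
and $2^K\le2\alpha_2$, this gives $s_\nu^2\nu^{2\beta_1}\le3$ and $\nu^{\beta_2}\le e^2$. Finally, $a$ and $\Delta$ are at
least $\exp(-2^K)\ge T^{-1/100}$, $|s|\le1$, and there are at most $T$ triples. Thus \eqref{eq.walk} applies, and
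$L\ge cK^{1/4}$.

\begin{theorem}\label{thm.lower}
Let $X_1,\dots,X_n$ be independent and uniform in $[0,1]^2$, $n\ge n_0$. Let $Y_1,\dots,Y_n$ be any points of the
square, deterministic or independent of the $X_k$. If $\frac1{\alpha_1}+\frac1{\alpha_2}=\frac12$ and
$4\le\alpha_2\le\infty$, then with probability at least $1-n^{-10}$,
$$
M_n(\alpha_1,\alpha_2)\ge c\,\big(\log\min(\alpha_2,\log\log n)\big)^{1/4}\sqrt{\frac{\log n}n}\,.
$$
\end{theorem}

Theorems~\ref{thm.upper} and~\ref{thm.lower} together give \eqref{eq.main}. With \eqref{eq.sub} and the monotonicity of
the norms in $\alpha$, they also determine the full range of exponents.

\begin{corollary}
Fix $\alpha_1,\alpha_2\in[1,\infty]$. For two independent uniform samples, $\sqrt{n/\log n}\,M_n(\alpha_1,\alpha_2)$ is
bounded in probability if and only if
$$
\frac1{\alpha_1}+\frac1{\alpha_2}\ge\frac12\qquad\text{and}\qquad\{\alpha_1,\alpha_2\}\ne\{2,\infty\}.
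$$
\end{corollary}

\end{document}
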